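\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newtheorem{example}[defn]{Example}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Pair}{\mathrm{Pair}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Commuting pairs and Noether's problem]{Commuting pairs, connective K-theory\\
and Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The Bogomolov multiplier of a finite group is the kernel of a map from its Schur multiplier to a group of
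  functions on commuting pairs. The cokernel of this map is shown to be a second obstruction to retract
  rationality of complex invariant fields. Applications include the simple groups $\mathrm{PSp}_{2n}(9)$ for
  $n \geq 2$ and infinitely many simple orthogonal groups: every unirational parametrisation of their linear
  quotients has degree divisible by $3$.
\end{abstract}

\maketitle

\section*{Introduction}
Let $G$ be a finite group, and let $V$ be a faithful complex representation of $G$. Noether's problem asks
whether $V/G$ is rational. D. Saltman \cite{saltman} found groups for which it is not even retract rational,
by means of the unramified Brauer group. F. Bogomolov \cite{bogomolov} computed that group in general. Each
class $b \in \HH^2(G, \Q/\Z)$ assigns a number $\eps_b(g,h)$ to any two commuting elements of $G$, namely the
commutator of their lifts to the central extension given by $b$. The unramified Brauer group consists of the
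classes with $\eps_b = 0$.

The functions $\eps_b$ are alternating, invariant under conjugation, and additive in $h$ on the whole
centraliser of $g$. We call any function with these properties a \emph{pairing}. Theorem \ref{mainthm} below
says that if $V/G$ is retract rational, then every pairing has the form $\eps_b$. More precisely, any integer
$d$ for which $d$ times the diagonal of a smooth projective model decomposes annihilates the cokernel of
$b \mapsto \eps_b$.

This criterion applies to groups for which the Brauer group gives no information. B. Kunyavski\u{\i}
\cite{kunyavskii} proved that the kernel vanishes for all simple groups, and Bogomolov conjectured that $V/G$
is stably rational for them; see \cite{moravec} for this conjecture, and \cite{maeda, scavia} for small
alternating groups. We show that the cokernel contains an element of order $3$ for
\begin{equation} \label{groups} \begin{aligned}
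  &\mathrm{PSp}_{2n}(9) && \text{with } n \geq 2,\\
  &\Omega_{2n+1}(9) && \text{with } n \geq 5 \text{ and } n \equiv 1, 2 \bmod 4,\\
  &\mathrm{P}\Omega^+_{2n}(9) && \text{with } n \geq 6 \text{ and } n \equiv 2 \bmod 4.
\end{aligned} \end{equation}
Hence the conjecture fails for these groups, even after coverings of degree prime to $3$. Our method does not
decide the weaker conjecture that the unramified cohomology of $V/G$ with constant finite coefficients
vanishes in positive degrees for simple $G$ \cite[Conj. 1.1]{bpt}.

The proof is topological. A pairing defines a class in $\HH^3(X, \Q/\Z)$ on a smooth projective model $X$ of
$V/G$. This class is supported on the boundary, so it vanishes at the generic point. A decomposition of the
diagonal expresses it by Gysin images from \emph{smooth} projective varieties of smaller dimension, and such
images lift to connective K-theory. Atiyah's computation of $K^*(BG)$ shows that only the pairings $\eps_b$
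allow such a lift. The idea of separating Gysin images from arbitrary classes supported on a divisor by
topological means is due to Benoist and Ottem \cite{benoist-ottem}, following Atiyah and Hirzebruch
\cite{atiyah-hirzebruch}. Birational invariants built from connective K-theory at the generic point are studied
in \cite{higherbrauer}, also in connection with Noether's problem.

Section \ref{pairings} introduces pairings and constructs one on each of the groups \eqref{groups}. The
associated cohomology classes are the subject of section \ref{classes}, and section \ref{ktheory} provides the
facts about connective K-theory that we need. The main theorem and its consequences are in section \ref{main}.

\section{Pairings on finite groups} \label{pairings}
Let $G$ be a group, and let $\Lambda$ be an abelian group with trivial $G$-action.

\begin{defn}
  A \emph{pairing} on $G$ with values in $\Lambda$ assigns to any two commuting elements $g, h \in G$ an
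  element $\eps(g,h) \in \Lambda$ such that
  \begin{itemize}
   \item[i)] $\eps(kgk^{-1}, khk^{-1}) = \eps(g,h)$ for all $k \in G$,
   \item[ii)] $h \mapsto \eps(g,h)$ is a homomorphism $C_G(g) \to \Lambda$ for every $g$,
   \item[iii)] $\eps(g,g) = 0$ and $\eps(h,g) = -\eps(g,h)$.
  \end{itemize}
  We write $\Pair(G)$ for the group of pairings with values in $\Q/\Z$.
\end{defn}

A principal $G$-bundle on $S^1 \times S^1$ is given by a commuting pair up to conjugation, so a pairing can be
evaluated on it. These conditions are familiar from the phases of discrete torsion in genus one \cite{vafa}.

\begin{example} \label{commutator}
  Given $b \in \HH^2(G, \Lambda)$, let $\eps_b(g,h)$ be the value of $b$ on the torus $S^1 \times S^1 \to BG$
  defined by $(g,h)$. Up to a sign convention, this is the commutator of lifts of $g$ and $h$ to the central
  extension with class $b$. Hence $\eps_b$ is a pairing.
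\end{example}

\begin{lemma} \label{abelian}
  Let $A$ be an abelian group.

  i) Every pairing on $A$ with values in $\Lambda$ equals $\eps_b$ for some $b \in \HH^2(A, \Lambda)$.

  ii) If $A$ is finite and $b \in \HH^2(A, \Z/N)$ is the reduction of an integral class, then $\eps_b = 0$.
\end{lemma}
\begin{proof}
  A pairing on $A$ is a homomorphism from $\bigwedge^2 A = \HH_2(A, \Z)$ to $\Lambda$, so i follows from the
  universal coefficient theorem. For finite $A$, the group $\HH^2(A, \Z)$ is torsion, so its elements vanish
  on every torus. This gives ii.
\end{proof}

\begin{prop} \label{construction}
  Each group $G$ in \eqref{groups} has a pairing $\eps \in \Pair(G)$ of order $3$. It is not of the form
  $\eps_b$ with $b \in \HH^2(G, \Q/\Z)$.
\end{prop}
\begin{proof}
  Let $F = \F_9 = \F_3(i)$ with $i^2 = -1$. For $c \in F$, put $\bar{c} = c^3$, $\Tr(c) = c + \bar{c}$ and
  $\nu(c) = c\bar{c}$. We have $G = \mathbf{G}(F)/Z$, where $\mathbf{G}$ is split and simply connected of type
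  $C_n$, $B_n$ or $D_n$, and the centre $Z$ is a $2$-group. Choose a Borel subgroup $\mathbf{B} =
  \mathbf{T}\mathbf{U}$ over $F$ and a Chevalley basis. Each simple root $\alpha$ defines a homomorphism
  $x_\alpha: \mathbf{U} \to \mathbb{G}_a$, with $x_\alpha(tut^{-1}) = \alpha(t) x_\alpha(u)$ for
  $t \in \mathbf{T}$.

  By \cite[\S 3]{steinberg}, an element $u \in \mathbf{U}(F)$ is regular if and only if all $x_\alpha(u)$ are
  nonzero, and then $\mathbf{B}$ is the only Borel subgroup containing it. Let $u$ be regular. Its centraliser
  $C(u)$ in $\mathbf{G}(F)$ lies in $\mathbf{B}(F)$, and hence in $Z \times \mathbf{U}(F)$ by the formula for
  $x_\alpha(tut^{-1})$.

  If $\alpha$ and $\beta$ are adjacent simple roots, then $\alpha - \beta$ is not a root, so their structure
  constant is $\pm 1$. Modulo root groups of height at least $3$, the commutator of $u$ with
  $v \in \mathbf{U}(F)$ therefore has the $(\alpha+\beta)$-coordinate
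  \begin{equation*}
    \pm \big( x_\alpha(u) x_\beta(v) - x_\beta(u) x_\alpha(v) \big).
  \end{equation*}
  Since the Dynkin diagram is connected, each $v \in \mathbf{U}(F)$ commuting with $u$ satisfies
  \begin{equation*}
    x_\alpha(v) = c(u,v) \, x_\alpha(u) \quad \text{for all simple roots } \alpha
  \end{equation*}
  with a unique $c(u,v) \in F$. Extending by zero on $Z$, we get a homomorphism $c(u, -): C(u) \to F$.

  Next we choose a set $S$ of simple roots, of odd cardinality, whose sum is twice a weight $\lambda$. In
  Bourbaki's notation, take $S = \{\alpha_n\}$ for $C_n$, with sum $2e_n$. For $B_n$ and $D_n$, take all
  $\alpha_j$ with $j$ odd. Their sum $e_1 - e_2 + e_3 - \cdots \pm e_n$ is twice a spin weight, and their number
  $\lceil n/2 \rceil$ is odd by the congruences in \eqref{groups}. Put
  \begin{equation*}
    s(u) := \prod_{\alpha \in S} \nu( x_\alpha(u)) \in \F_3^*.
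  \end{equation*}
  Conjugation by $t \in \mathbf{T}(F)$ multiplies $s(u)$ by $\nu(\lambda(t))^2 = 1$. Thus $s$ and $c$ are both
  invariant under conjugation by $\mathbf{B}(F)$.

  Now let $g, h \in G$ commute. The $3$-part of $g$ has a unique unipotent lift $u \in \mathbf{G}(F)$. By this
  uniqueness, every lift $\tilde{h}$ of $h$ commutes with $u$. If $u$ is not regular, put $\eps(g,h) := 0$.
  Otherwise conjugate the pair such that $u$ lies in the Sylow subgroup $\mathbf{U}(F)$, and put
  \begin{equation*}
    \eps(g,h) := s(u) \cdot \Tr \big( i \cdot c(u, \tilde{h}) \big) \in \F_3 \cong \tfrac{1}{3}\Z/\Z.
  \end{equation*}
  The conjugating element is unique up to $\mathbf{B}(F)$, so $\eps$ is well defined and invariant under
  conjugation. It is additive in $h$, and $\eps(g,g) = 0$ because $\Tr(i) = 0$.

  To check antisymmetry, let $v$ be the unipotent part of $\tilde{h}$. If neither $u$ nor $v$ is regular, both
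  values vanish. So we may assume that $u \in \mathbf{U}(F)$ is regular. Put $c := c(u,v)$. If $c = 0$, then
  $v$ is not regular, and again both values vanish. If $c \neq 0$, then $v$ is regular, $c(v,u) = c^{-1}$, and
  $s(v) = \nu(c) s(u)$ since $|S|$ is odd. Hence
  \begin{equation*}
    \eps(h,g) = s(u) \, \nu(c) \, \Tr( i c^{-1}) = s(u) \Tr( i \bar{c}) = - s(u) \Tr( ic) = -\eps(g,h).
  \end{equation*}

  To see that $\eps \neq 0$, identify $\mathbf{U}$ with its image in the natural symplectic or orthogonal
  representation. Let $e$ be the sum of the simple root vectors. The Cayley transforms
  \begin{equation*}
    u_c := (1 + ce)(1 - ce)^{-1} = 1 + 2ce + \cdots, \qquad c \in F,
  \end{equation*}
  are commuting elements of $\mathbf{U}(F)$ with $x_\alpha(u_c) = 2c$ for all $\alpha$. Therefore
  $\eps(u_1, u_i) = s(u_1) \Tr(-1) \neq 0$.

  Finally, the Schur multipliers of the groups \eqref{groups} have order $2$ or $4$ \cite[\S 6.1]{gls}. So no
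  $\eps_b$ has order $3$.
\end{proof}

\begin{rem}
  The construction also works for $\mathrm{PSp}_2(9) \cong A_6$. There the last step fails, because $A_6$ has
  an exceptional triple cover.
\end{rem}

\section{The cohomology class of a pairing} \label{classes}
From now on $G$ is finite, varieties are complex, and cohomology refers to the analytic topology.

\begin{defn}
  A \emph{compactified $G$-bundle} $(X, W)$ consists of a connected smooth projective variety $X$, the
  complement $W$ of a simple normal crossing divisor $B \subset X$, and a principal $G$-bundle on $W$. A
  \emph{morphism} $f: (X', W') \to (X, W)$ is a morphism $X' \to X$ with $f(W') \subseteq W$ such that the
  bundle on $W'$ is the pull-back of the bundle on $W$.
\end{defn}

We stratify $X$ by recording which components of $B$ pass through a point. Let $\mathbb{D}$ be the closed unit
disc. A \emph{tube} is a continuous map $\varphi: \mathbb{D} \times S^1 \to X$ that sends the \emph{core}
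$\{0\} \times S^1$ into a single stratum and everything else into $W$. It defines a class
$[\varphi] \in \HH_3(X, W; \Z)$. Given a pairing $\eps$, we write $\eps(\varphi)$ for its value on the
$G$-bundle over the boundary torus $\partial \mathbb{D} \times S^1$.

Let $\Sigma$ be the singular locus of $B$. Small normal discs along a loop in $B \setminus \Sigma$ form a tube,
which we call \emph{normal}. We denote the connecting maps of pairs by $\delta$, with the sign convention
$\langle \delta a, z \rangle = \langle a, \partial z \rangle$.

\begin{prop} \label{class}
  For each pairing $\eps$ on $G$ with values in $\Lambda$, there is a unique class
  $y_\eps \in \HH^3(X, W; \Lambda)$ such that $\langle y_\eps, [\varphi] \rangle = \eps(\varphi)$ for all tubes
  $\varphi$.
\end{prop}
\begin{proof}
  All cohomology in this proof has coefficients in $\Lambda$. As $\Sigma$ has real codimension $4$, we have
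  $\HH^3(X, X \setminus \Sigma) = 0$ and thus an exact sequence
  \begin{equation} \label{supports}
    0 \longrightarrow \HH^3(X, W) \longrightarrow \HH^3(X \setminus \Sigma, W) \longrightarrow
    \HH^4(X, X \setminus \Sigma).
  \end{equation}
  The Thom isomorphism identifies the middle group with $\HH^1(B \setminus \Sigma)$, by evaluation on normal
  tubes. This proves uniqueness.

  Let $D$ be a component of $B \setminus \Sigma$, and let $\Omega$ be a punctured tubular neighbourhood of $D$,
  with monodromy $\rho: \pi_1(\Omega) \to G$. The kernel of the surjection $\pi_1(\Omega) \to \pi_1(D)$ is
  generated by the meridian $\mu$, which is central. So $\gamma \mapsto \eps(\rho(\mu), \rho(\gamma))$ is a
  homomorphism on $\pi_1(\Omega)$. It kills $\mu$, and hence defines a class in $\HH^1(D)$. Together these
  classes form an element $x \in \HH^3(X \setminus \Sigma, W)$ whose value on each normal tube $\varphi$ is
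  $\eps(\varphi)$.

  Consider a loop $\gamma$ in a stratum of codimension $k$. Choose a tubular neighbourhood of the stratum in
  which the $k$ branches of $B$ become the coordinate hyperplanes in a sum of $k$ complex line bundles. These
  line bundles are trivial after pull-back along $\gamma$. We obtain a map
  \begin{equation*}
    P := \C^k \times S^1 \longrightarrow X
  \end{equation*}
  under which the inverse image of $W$ is $P^\circ = (\C^*)^k \times S^1$. Let $P_\Sigma$ be the inverse image
  of $\Sigma$. The space $P^\circ$ is a classifying space for $\Z^{k+1}$. By lemma \ref{abelian}.i, there is a
  class $a \in \HH^2(P^\circ)$ that agrees with $\eps$ on all tori in $P^\circ$. The pull-back of $x$ to
  $\HH^3(P \setminus P_\Sigma, P^\circ)$ is the restriction of $\delta a \in \HH^3(P, P^\circ)$, because both
  have the same values on normal tubes.

  The last group in \eqref{supports} is a sum of copies of $\Lambda$, one for each irreducible component of
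  $\Sigma$. Each copy is detected on a transversal slice $\C^2$ at a general point of that component. The
  previous paragraph with $k = 2$ shows that $x$ extends over such a slice. So $x$ comes from a class
  $y_\eps \in \HH^3(X, W)$.

  The sequence \eqref{supports} for $P$ now shows that $y_\eps$ pulls back to $\delta a$, for every $k$ and
  $\gamma$. Let $\varphi$ be any tube, with core $\gamma$. After shrinking $\mathbb{D}$, it lies in the tubular
  neighbourhood, and its projection to the stratum is homotopic to $(z, \theta) \mapsto \gamma(\theta)$. Lifting
  this homotopy to the line bundles deforms $\varphi$ through tubes into one that factors through $P$. Hence
  $\langle y_\eps, [\varphi] \rangle = \langle a, \partial [\varphi] \rangle = \eps(\varphi)$.
\end{proof}

\begin{cor} \label{functorial}
  i) The class $y_\eps$ is additive in $\eps$ and natural in $\Lambda$.

  ii) For $b \in \HH^2(G, \Lambda)$, we have $y_{\eps_b} = \delta b$, where $b$ is pulled back along $W \to BG$.

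  iii) For each morphism $f: (X', W') \to (X, W)$, the class $f^* y_\eps$ is the class of $\eps$ on $(X', W')$.
\end{cor}
\begin{proof}
  Parts i and ii follow by evaluating on tubes. For iii, let $D'$ be a component of the smooth locus of
  $X' \setminus W'$. Some dense Zariski open subset of $D'$ is mapped into a single stratum of $X$, and loops
  in this subset generate $\HH_1(D', \Z)$. If $\varphi$ is a normal tube over such a loop, then
  $f \circ \varphi$ is a tube in $X$, and $\eps(f \circ \varphi) = \eps(\varphi)$. So the two classes agree on
  these tubes, and they are equal by \eqref{supports}.
\end{proof}

We denote the image of $y_\eps$ in $\HH^3(X, \Lambda)$ by $\bar{y}_\eps(X)$.

\section{Connective K-theory} \label{ktheory}
Let $\ku$ be the connective complex K-theory spectrum. For integers $N \geq 1$ and $m \geq 0$, we consider the
$\ku$-modules
\begin{equation*}
  E := \ku/N \qquad\text{and}\qquad E_m := (\tau_{\leq 2m} \ku)/N.
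\end{equation*}
The homotopy groups of $E_m$ are $\Z/N$ in degrees $0, 2, \ldots, 2m$ and zero otherwise. In particular, $E_0$
represents ordinary cohomology with coefficients in $\Z/N$, and $E$ is the homotopy limit of the $E_m$. A class
in $\HH^j(T, \Z/N)$ is called \emph{liftable} if it comes from $E^j(T)$, and \emph{integral} if it comes from
$\HH^j(T, \Z)$. We always regard $\Z/N$ as the subgroup $\frac{1}{N}\Z/\Z$ of $\Q/\Z$.

\begin{lemma} \label{atiyah}
  Let $G$ be a finite group, and fix $N$.

  i) For every $m$, there is an $m' \geq m$ such that $E_{m'}^3(BG) \to E_m^3(BG)$ is zero.

  ii) For large $m$, all classes in the image of $E_m^2(BG) \to \HH^2(G, \Z/N)$ are integral.
\end{lemma}
\begin{proof}
  By Atiyah's theorem \cite{atiyah, atiyah-segal}, $K^1(BG) = 0$, and $K^0(BG)$ is the completion of the
  representation ring at the augmentation ideal. This completion is torsionfree: its reduced part embeds into
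  the product, over all primes $p$, of the $p$-adically completed augmentation ideals of the Sylow
  $p$-subgroups.

  The functors $\ku^3$ and $\ku^4$ are represented by $SU$ and $BSU$. As spaces, $U \simeq SU \times S^1$ and
  $BU \simeq BSU \times \C\PP^\infty$. So $\ku^3(BG)$ embeds into $K^1(BG)$, and $\ku^4(BG)$ embeds into
  $K^0(BG)$. The exact sequences
  \begin{equation} \label{bockstein}
    0 \longrightarrow \ku^j(T)/N \longrightarrow E^j(T) \longrightarrow \ku^{j+1}(T)[N] \longrightarrow 0
  \end{equation}
  then give $E^3(BG) = 0$ and $E^2(BG) = \ku^2(BG)/N$. In particular, liftable classes in $\HH^2(G, \Z/N)$ are
  integral.

  The groups $E_m^j(BG)$ are finite, and $E^j(BG)$ surjects onto their inverse limit by the Milnor sequence.
  For fixed $m$, the images of $E_{m'}^j(BG)$ in $E_m^j(BG)$ therefore stabilise to the image of $E^j(BG)$.
  Both claims follow.
\end{proof}

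Let $h$ be one of the theories $E$, $E_m$. Complex manifolds are oriented for $\ku$. So a morphism
$f: X' \to X$ of connected smooth projective varieties has Gysin maps
\begin{equation*}
  f_!: h^j(X') \longrightarrow h^{j + 2 \dim X - 2 \dim X'}(X),
\end{equation*}
and they commute with the maps between these theories. If $f$ is birational, then $f_! f^*$ is the identity on
ordinary cohomology. If moreover $f$ is an isomorphism over a Zariski open subset $W \subseteq X$, then there
are relative Gysin maps
\begin{equation} \label{relative}
  f_!: h^j(X', W) \longrightarrow h^j(X, W) \qquad\text{with}\qquad f_! \circ \delta = \delta
  \ \text{ on } h^{j-1}(W).
\end{equation}
Indeed, Poincar\'e--Lefschetz duality identifies $h^j(X, W)$ with $h_{2 \dim X - j}(X \setminus W)$, and $f_!$
is the push-forward in homology.

\begin{defn}
  Let $X$ be a connected smooth projective variety, and let $d \geq 1$. We say that $d\Delta_X$
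  \emph{decomposes} if it is rationally equivalent to $X \times z + \Gamma$, where $z$ is a zero-cycle and no
  component of the cycle $\Gamma$ dominates the first factor of $X \times X$.
\end{defn}

This property is a birational invariant. It holds with $d = 1$ if $X$ is retract rational, and in particular if
$X$ is stably rational \cite[\S 1]{ct-pirutka}. If $Y \dashrightarrow X$ is dominant and generically finite of
degree $d$, and $\Delta_Y$ decomposes, then $d\Delta_X$ decomposes: resolve the map and push forward.

\begin{prop} \label{lifting}
  Suppose that $d\Delta_X$ decomposes, and let $y \in \HH^3(X, \Z/e)$. Then there is a multiple $N$ of $e$ such
  that the image of $dy$ in $\HH^3(X, \Z/N)$ is liftable.
\end{prop}
\begin{proof}
  Write $\Gamma = \sum n_j \Gamma_j$ with $\Gamma_j$ irreducible. Let $f_j: D_j \to X$ be a resolution of the
  image of $\Gamma_j$ in the first factor, and let $c_j \geq 1$ be its codimension. We can choose a resolution
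  of $\Gamma_j$ whose first projection factors through $D_j$. Let the decomposition act on $y$, pulling back
  from the second factor and pushing forward to the first. The term $X \times z$ acts as zero, so
  \begin{equation*}
    dy = \sum_j (f_j)_! \, x_j \qquad\text{with}\qquad x_j \in \HH^{3 - 2c_j}(D_j, \Z/e).
  \end{equation*}
  Only the terms with $c_j = 1$ can be nonzero. Gysin maps preserve liftable classes. Thus it suffices to show
  that, for $D$ smooth and projective, any $x \in \HH^1(D, \Z/e)$ becomes liftable for all sufficiently
  divisible $N$.

  The Bockstein of $x$ in $\HH^2(D, \Z)$ is the first Chern class of a line bundle $L$ of finite order. The
  class $[L] - 1 \in \ku^2(D) = \widetilde{K}^0(D)$ has zero Chern character, so it is torsion. Let $N$ be a
  multiple of its order and of $e$. By \eqref{bockstein}, $[L] - 1$ is the Bockstein of some $\xi \in E^1(D)$.
  The images of $\xi$ and $x$ in $\HH^1(D, \Z/N)$ have the same Bockstein, so they differ by an integral class.
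  Integral classes of degree $1$ lift to $\ku^1(D) = [D, U]$, since $\det: U \to S^1$ has a section.
\end{proof}

\section{The main theorem} \label{main}

\begin{thm} \label{mainthm}
  Let $V_1$ be a faithful complex representation of a finite group $G$, and let $X_1$ be a smooth projective
  model of $V_1/G$. If $d\Delta_{X_1}$ decomposes, then $d$ annihilates the cokernel of
  \begin{equation*}
    \HH^2(G, \Q/\Z) \longrightarrow \Pair(G), \qquad b \longmapsto \eps_b.
  \end{equation*}
\end{thm}
\begin{proof}
  Let $\eps \in d \cdot \Pair(G)$. We have to find a class $b$ with $\eps = \eps_b$. For a faithful
  representation $V$, we denote by $V^\circ$ the open subset on which $G$ acts freely.

  i) We first choose the coefficients, and then a large representation. By resolution of singularities, we may
  assume that $(X_1, V_1^\circ/G)$ is a compactified $G$-bundle. According to proposition \ref{lifting} and
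  corollary \ref{functorial}.i, there is an $N$ such that $\eps$ has values in $\Z/N$ and
  $\bar{y}_\eps(X_1) \in \HH^3(X_1, \Z/N)$ is liftable. We fix this $N$. From here on, ordinary cohomology has
  coefficients in $\Z/N$.

  Choose $m$ such that lemma \ref{atiyah}.ii holds for all abelian subgroups of $G$, and then $m'$ as in lemma
  \ref{atiyah}.i for $G$ and $m$. Put $V := V_1^{\oplus r}$ with $r = m' + 3$. The complement of $V^\circ$ has
  codimension at least $r$, so $V^\circ$ is $(2r-2)$-connected. For every subgroup $A \subseteq G$, the
  classifying map of $V^\circ \to V^\circ/A$ therefore induces isomorphisms
  \begin{equation} \label{approx}
    E_l^j(BA) \cong E_l^j(V^\circ/A) \qquad\text{for } j \leq 3 \text{ and } l \leq m'.
  \end{equation}
  Put $W := V^\circ/G$, and choose a compactified $G$-bundle $(X, W)$.

  ii) We claim that $\bar{y}_\eps(X)$ is liftable, for the same $N$. The open subset
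  $W' := (V_1^\circ \times V_1^{\oplus (r-1)})/G$ of $W$ projects to $V_1^\circ/G$. By resolution of
  singularities, there is a compactified $G$-bundle $(X', W')$ with morphisms $p: X' \to X$ and $q: X' \to X_1$
  that extend the inclusion and the projection. Corollary \ref{functorial}.iii gives
  $p^* \bar{y}_\eps(X) = q^* \bar{y}_\eps(X_1)$. Since $p$ is birational,
  \begin{equation*}
    \bar{y}_\eps(X) = p_! \, q^* \bar{y}_\eps(X_1),
  \end{equation*}
  and this class is liftable.

  iii) Choose a lift in $E^3(X)$. Its image in $E_m^3(W)$ comes from $E_{m'}^3(W)$, so it vanishes by
  \eqref{approx} and the choice of $m'$. Hence its image in $E_m^3(X)$ comes from a class
  \begin{equation*}
    \eta \in E_m^3(X, W).
  \end{equation*}
  Let $\eta_0 \in \HH^3(X, W)$ be the image of $\eta$. Then $y_\eps - \eta_0$ maps to zero in $\HH^3(X)$, so it
  equals $\delta b$ for some $b \in \HH^2(W) = \HH^2(G)$. By corollary \ref{functorial}, this means
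  \begin{equation*}
    \eta_0 = y_{\eps'} \qquad\text{with}\qquad \eps' := \eps - \eps_b.
  \end{equation*}
  It remains to show that $\eps'$ vanishes on every abelian subgroup $A \subseteq G$.

  iv) By lemma \ref{abelian}.i, the restriction of $\eps'$ to $A$ is $\eps_a$ for some $a \in \HH^2(A)$. Put
  $W_A := V^\circ/A$, and identify $\HH^2(A)$ with $\HH^2(W_A)$ by \eqref{approx}.

  The action of $A$ on $V$ is diagonalisable. So $\PP(V \oplus \C)/A$ is a projective toric variety, and its
  smooth locus contains $W_A$. A toric resolution yields a smooth projective toric variety $Y$ that contains
  $W_A$ as an open subset. The integral cohomology of $Y$ is torsionfree and concentrated in even degrees.
  Consequently $E_m^3(Y) = 0$, and all classes in $\HH^2(Y)$ are integral.

  Choose a smooth projective compactification $Y'$ of $W_A$ with simple normal crossing boundary such that the
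  inclusion into $Y$ and the projection to $W$ extend to morphisms
  \begin{equation*}
    \sigma: Y' \longrightarrow Y \qquad\text{and}\qquad f: Y' \longrightarrow X.
  \end{equation*}
  Then $\sigma$ is an isomorphism over $W_A$. The pull-back of the $G$-bundle to $W_A$ is induced from the
  $A$-bundle $V^\circ \to W_A$. Corollary \ref{functorial} therefore gives
  \begin{equation*}
    f^* \eta_0 = \delta a \in \HH^3(Y', W_A).
  \end{equation*}
  By \eqref{relative}, the class $\sigma_! f^* \eta \in E_m^3(Y, W_A)$ maps to $\delta a \in \HH^3(Y, W_A)$.
  Since $E_m^3(Y) = 0$, we can write
  \begin{equation*}
    \sigma_! f^* \eta = \delta \kappa \qquad\text{with}\qquad \kappa \in E_m^2(W_A) = E_m^2(BA).
  \end{equation*}
  The image $\kappa_0 \in \HH^2(A)$ of $\kappa$ is integral by the choice of $m$. Moreover
  $\delta(a - \kappa_0) = 0$, so $a - \kappa_0$ extends to $Y$ and is integral on $W_A$. As
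  $\HH^2(W_A, \Z) = \HH^2(A, \Z)$, we conclude that $a$ is integral. Now lemma \ref{abelian}.ii gives
  $\eps_a = 0$, as required.
\end{proof}

\begin{cor}
  If $V/G$ is retract rational for a faithful complex representation $V$ of $G$, then $b \mapsto \eps_b$ is an
  isomorphism $\HH^2(G, \Q/\Z) \cong \Pair(G)$.
\end{cor}
\begin{proof}
  The map is surjective by theorem \ref{mainthm} with $d = 1$. Its kernel is the unramified Brauer group of
  $V/G$ \cite{bogomolov}, which vanishes for retract rational varieties \cite{saltman}.
\end{proof}

\begin{cor} \label{simple}
  Let $G$ be one of the simple groups \eqref{groups}, and let $V$ be any faithful complex representation of $G$.
  \begin{itemize}
   \item[i)] If $Y$ is retract rational, then every dominant, generically finite rational map
    $Y \dashrightarrow V/G$ has degree divisible by $3$.
   \item[ii)] If $H \subseteq G$ is a subgroup of index prime to $3$, then $V/H$ is not retract rational.
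  \end{itemize}
  In particular, $V/G$ is not stably rational.
\end{cor}
\begin{proof}
  By proposition \ref{construction}, the cokernel in theorem \ref{mainthm} contains an element of order $3$. If
  the map in i has degree $d$, then $d\Delta_X$ decomposes for a smooth projective model $X$ of $V/G$. Hence
  $3$ divides $d$. Part ii is the special case $Y = V/H$.
\end{proof}

\begin{cor}
  The groups \eqref{groups} have no generic polynomial over any field $k$ of characteristic $0$.
\end{cor}
\begin{proof}
  A generic polynomial over an infinite field $k$ makes the invariant field of the regular representation
  retract rational over $k$, by results of Saltman and DeMeyer \cite[Chapter 5]{jly}. The rational maps that
  express this are defined over a finitely generated subfield of $k$. That subfield embeds into $\C$, which
  contradicts corollary \ref{simple}.
\end{proof}

\end{document}
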